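\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.} }

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{The derived Uhlenbeck stack of a surface.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective surface and $G$ a simple, simply
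connected group with dual Coxeter number $\check h$. A family of $G$-bundles
on $X$ can degenerate by losing part of its second Chern class at finitely many
points. Recording the loss as a zero cycle leads to the Uhlenbeck space, which
as a set is
$$
Uhl_n=\coprod_{s\geq 0} Bun_{n-s}\times Sym^sX ,
$$
where $Bun_n$ parametrizes bundles with $c_2=n$.

Ginzburg asked for an algebraic construction of $Uhl_n$ for all $X$ and $G$.
Braverman, Finkelberg and Gaitsgory \cite{BFG} gave one for framed bundles on
the plane, where deformations are unobstructed. On a general surface the groups
$H^2(\ad P)$ need not vanish, and the dimension can exceed the expected value
$$
d_n=2\check h\, n-\dim G\cdot\chi(\OO_X).
$$
For this reason Baranovsky \cite{B1} proposed to construct a \emph{derived}
Uhlenbeck space $DUhl_n$, and proved his algebraization theorem as a first step
towards it. The open stratum has a derived structure because it is a stack of
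maps from $X$ to $BG$. The problem is to continue this structure across the
boundary, whose points are not maps.

In this paper we construct $DUhl_n$ for every $X$ and $G$, with no stability
condition. It is a canonical derived Artin stack, it has the points listed
above, and it contains the derived stack of bundles as an open substack. We
also determine its local structure. Let $M_m$ be the normalization of the
Uhlenbeck space of the plane of charge $m$. Near a point $(P,\sum n_ix_i)$ the
stack $DUhl_n$ has a smooth chart which is the derived zero locus of a map
$$
ob:\ H^1(X,\ad P)\times\prod_i M_{n_i}\longrightarrow H^2(X,\ad P),
$$
defined in an \'etale neighbourhood of the origin. Thus the singularities of
Uhlenbeck spaces of all surfaces are reduced to those of the plane. It follows
that $DUhl_n$ has a virtual structure sheaf. The semistable locus has a proper
good moduli space, and so $K$-theoretic Donaldson numbers, studied in rank two
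in \cite{GNY}, are defined for every $G$, including the exceptional groups.

The proof rests on two facts. First, Baranovsky's criterion for algebraization
is local at the singular points. A degenerating family can therefore be moved
from $X$ to the plane and back, which gives the local structure when
$H^2(\ad P)=0$. Second, a suitable Hecke modification along the exceptional
curve of a blow-up lowers $\dim H^2(\ad P)$ by one. We use these modifications
to produce derived charts, which we then glue.

Earlier, coarse Uhlenbeck spaces of semistable bundles were constructed by Li
\cite{Li} in rank two and by Balaji \cite{Bal}, as reduced schemes, for
semisimple groups. For vector bundles Tajakka \cite{Taj} related them to moduli
of complexes. Baranovsky \cite{B2} defined an Uhlenbeck functor and left its
algebraicity open. The auxiliary stack of Section 3.1 borrows the use of
pencils, determinant bundles and Cramer's rule from \cite{FGK}, \cite{BFG} and
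\cite{B2}. Our charts are an algebraic counterpart of the gluing construction
of Taubes and Donaldson, see \cite{Tau} and Chapter 7 of \cite{DK}. The idea of
removing obstructions by raising $c_2$ is also Taubes's. We obtain $DUhl_n$ by
descent, and describe its functor of points explicitly only on normal schemes.
We do not discuss deformations of $X$.

Section 2 fixes notation and proves the local form of the algebraization
criterion. Section 3 treats the unobstructed case, see Theorem \ref{gluing}.
Section 4 introduces the Hecke modifications. The main result is Theorem
\ref{main} in Section 5. Section 6 deals with the virtual structure sheaf and
with compactness.

\section{Rational bundles and algebraization.}

\subsection{Setup}

We work over $\C$, and all test schemes $T$ are noetherian. The letter $Y$
denotes any smooth connected projective surface, with a very ample $\OO(1)$.
Fix an embedding $G\subset SL(V)$ with $\dim V=r$ and Dynkin index $q$. For a
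$G$-bundle $P$ we write $F=P_V$. The integer $c_2(P)$ is normalized by
$c_2(F)=q\,c_2(P)$, so that
\begin{equation}\label{RR}
\chi(\ad P)=\dim G\cdot\chi(\OO_Y)-2\check h\,c_2(P).
\end{equation}
We call $P$ \emph{unobstructed} if $H^2(\ad P)=0$.

For a variety $\Pi$, an open subset of $\Pi_T=\Pi\times T$ is \emph{dense} if it
meets every fiber over $T$. It is \emph{big} if its complement has codimension
$\geq2$ in every fiber. Restriction of sections of a vector bundle to a dense
open subset is injective. If $\Pi$ is smooth, restriction to a big open subset is
bijective (Hartogs).

A \emph{rational bundle} over $T$ is a $G$-bundle $P$ on a big open subset
$j:U\hookrightarrow Y_T$, up to shrinking $U$. Locally on $T$, a presentation of
$F^\vee$ gives a sequence
\begin{equation}\label{kernel}
0\to F\to\OO(a)^N\to\OO(a')^{N'}
\end{equation}
on $U$ which stays exact after any base change. Hence $j_*F$ is coherent. Since
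$SL(V)/G$ is affine, $P$ extends to the open set where $j_*F$ is locally free.
This maximal domain commutes with flat base change, so rational bundles form a
stack $Rat(Y)$. Over a field the maximal domain is all of $Y$. We always regard
the fibers $P_t$ as bundles on the whole surface.

\begin{lemma}\label{closed}
\begin{enumerate}
\item[(i)] Let $\sigma$ be a section of a vector bundle on a dense open
$W\subset\Pi_T$. The vanishing of $\sigma$ is a closed condition on $T$-schemes.
If $\Pi$ is smooth and projective and the bundle is given on a big open
$W'\supset W$, so is the condition that $\sigma$ extends to $W'$.
\item[(ii)] Let $U\subset Y_T$ be big. The sections of an affine $U$-scheme of
finite type are represented by an affine $T$-scheme of finite type. In
particular $Rat(Y)$ has affine diagonal, and unobstructedness of $P_t$ is an open
condition on $t$.
\item[(iii)] Rational bundles with a map $\OO(-a)^N\to F$ which is surjective on
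a big open set are represented by a scheme $Pl$ of finite type.
\end{enumerate}
\end{lemma}
\pf We may work locally on $T=\Spec A$.

$(i)$ Over an affine open subset of $\Pi$ the components of $\sigma$ are
fractions $g/f$ with $f$ nonzero on each fiber. So $\sigma$ vanishes if and only
if the coefficients of the numerators do. For the second claim, embed the bundle
as a subbundle of $\OO(a)^N$ and write the components as $g/f$ with
$f\in H^0(\Pi,\OO(b))\otimes A$ nonzero on each fiber. The condition is that $g$
lie in $f\cdot H^0(\Pi,\OO(a))\otimes A$. It is closed because multiplication by
$f$ is fiberwise injective and so has locally free cokernel.

$(ii)$ Embed the scheme in the total space of $\OO(a)^N$, whose sections form an
affine space, and apply $(i)$. For the last claim use Serre duality.

$(iii)$ For $G=SL(V)$ the data are equivalent to the $r\times r$ minors of the
map. These are sections of $\OO(ra)$ on $Y_T$ which satisfy the Pl\"ucker
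relations and have finitely many common zeros in each fiber. Reductions to $G$
are represented by $(ii)$. $\square$

\subsection{Algebraization is local.}

Let $(R,\m)$ be a complete noetherian local ring with residue field $\C$, and put
$R_p=R/\m^{p+1}$. Let $Z\subset Y$ be finite. A \emph{formal family} is a
compatible system of $G$-bundles $P_p$ on $(Y\setminus Z)\times\Spec R_p$. An
\emph{algebraization} is a rational bundle over $R$, defined along
$Y\setminus Z$, which induces it. It is unique by Lemma \ref{closed}$(ii)$. For
$x\in Z$ let $D_x^\circ=\Spec\widehat{\OO}_{Y,x}\setminus x$ and set
$$
\Gamma_x=\varprojlim_p H^0(D_x^\circ,F_p).
$$
The following is a variant of the criterion in Section 2.3 of \cite{B1}.

\begin{prop}\label{alg}
A formal family admits an algebraization if and only if $\Gamma_x$ generates
$F_0$ on $D_x^\circ$ for each $x\in Z$. In that case $\Gamma_x$ is the completed
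stalk of $j_*F$ at $x$.
\end{prop}
\pf If there is an algebraization, then by Hartogs both $\Gamma_x$ and the
completed stalk are the kernel of the second map in \eqref{kernel}, completed at
$x$. This gives the last statement and the ``only if'' part.

Conversely, choose finitely many elements of each $\Gamma_x$ which generate
$F_0$. Let $\mathcal{E}_p$ be the coherent extension of $F_p$ to $Y$ whose
completed stalks at $Z$ are generated by these elements. The maps
$\mathcal{E}_p\to\mathcal{E}_{p-1}$ are surjective. Their kernels $\mathcal{K}_p$
form a graded submodule of $j_*F_0\otimes gr(R)$, which is therefore finitely
generated. By Serre's theorem there is an $a$ such that
$H^1(\mathcal{K}_p(a))=0$ for all $p$ and $\mathcal{E}_0(a)$ is globally
generated. So there are compatible surjections $\OO(-a)^N\to F_p$. They define an
$R$-point of $Pl$, which is the required algebraization. $\square$

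\section{The unobstructed case.}

\subsection{Quasibundles.}

We begin with an auxiliary stack which has too many points but is easily seen to
be algebraic.

Let $\Lambda=|\OO(1)|$, and let $\Lambda_x\subset\Lambda$ be the hyperplane of
curves through $x$. For a rational bundle $(U,P)$ the curves $C\subset U$ form a
dense open set $\Lambda_U\subset\Lambda_T$. It carries the line bundle
$$
\lambda_P=\det R\Gamma(C,F)^{-1}\otimes\det R\Gamma(C,\OO)^{r}.
$$
If $U=Y_T$, its degree along $\Lambda$ is $q\,c_2(P)$.

Put $\Pi=Y\times\Lambda\times\Lambda$. Let $\Pi^\circ$ be the big open set of
triples $(x,C',C'')$ such that $\Delta=C'\cap C''$ is finite and
$x\notin\Delta$. Let $C$ be the curve through $x$ in the pencil spanned by $C'$
and $C''$. This defines a flat surjection $\Pi^\circ\to\Lambda$ with
geometrically integral generic fiber, and $\Delta$ is an ample Cartier divisor on
$C$.

Let $l$ be so large that $K=R\Gamma(C,F(l\Delta))$ has Euler characteristic
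$\chi>0$, and put $A=H^0(F(l\Delta)/F(-l\Delta))$. Locally $K$ is a complex of
vector bundles $K^0\to K^1$ with a map $K^0\to A\oplus F_x$. The top exterior
power of $K^0\to K^1\oplus A\oplus F_x$ has a component
$$
\kappa_l:\ \det K\longrightarrow{\textstyle\bigwedge^{\chi-1}}A\otimes F_x .
$$
It vanishes at points where $H^1(K)\neq0$. Elsewhere it is
$\sum\pm(e_1\wedge\dots\widehat{e_i}\dots\wedge e_\chi)\otimes e_i(x)$ for a basis
$e_i$ of $H^0(K)$. As the stack of bundles on the curves $C$ is smooth, this
shows that $\kappa_l$ does not depend on the choices.

We can view $\kappa_l$ as a section of
$\lambda_P\otimes\mathcal{W}_l\otimes F_x$, where the vector bundle
$\mathcal{W}_l$ depends only on $C$, $\Delta$ and $F|_{2l\Delta}$. So
$\mathcal{W}_l\otimes F_x$ is defined on the big open set
$\Pi_U\subset\Pi^\circ_T$ where $\Delta\cup x\subset U$, while $\kappa_l$ is
defined where $C\subset U$. For $l\gg0$ the map $H^0(K)\to A$ is injective,
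$H^1(K)=0$, and $F(l\Delta)$ is globally generated. Therefore
\begin{equation}\label{cramer}
\kappa_l:(\lambda_P\otimes\mathcal{W}_l)^\vee\to F_x
\quad\text{is surjective for } l\gg0 .
\end{equation}

\noindent\textbf{Definition.} A \emph{quasibundle} of degree $n$ over $T$ consists
of a rational bundle $P$, a line bundle $L$ on $T$, and a homomorphism
$\iota:\lambda_P\to\OO_\Lambda(qn)\boxtimes L$ given on a dense open subset of
$\Lambda_U$. We require that $\iota$ be nonzero on each fiber and that every
$\iota(\kappa_l)$ extend regularly to $\Pi_U$. Quasibundles form a stack
$\V_n(Y)$.

\medskip
By Hartogs the condition does not depend on $U$. By \eqref{cramer} and faithful
flatness, it forces $\iota$ to be regular on $\Lambda_U$. So over a field a
quasibundle is a bundle $P$ on $Y$ together with an arbitrary effective divisor
$\Xi=\mathrm{div}(\iota)$ on $\Lambda$ of degree $q(n-c_2(P))$. We call a point
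$x$ \emph{singular} if $\Lambda_x\subset\Xi$.

\begin{prop}\label{quasi}
\begin{enumerate}
\item[(i)] The morphism $\V_n(Y)\to Rat(Y)$ is representable and proper.
\item[(ii)] The singular points of a quasibundle over $T$ form a closed subset
$Z\subset Y_T$, finite over $T$, and $P$ extends to its complement.
\item[(iii)] $\V_n(Y)$ is an algebraic stack locally of finite type, containing
$Bun_n(Y)$ as an open substack.
\end{enumerate}
\end{prop}
\pf

\step{1} Fix $P$ over $T$. Locally on $T$, embed $\mathcal{W}_l\otimes F_x$ in a
sum of line bundles coming from $\Pi$. By \eqref{cramer} we can choose a
component $\sigma$ of some $\kappa_l$ which is nonzero on each fiber. Then
$\iota(\sigma)$ defines a point $g$ of a fixed complete linear system on $\Pi$,
and $g$ determines $(L,\iota)$. A given $g$ arises in this way if and only if
$g/\sigma$ descends along $\Pi^\circ\to\Lambda$ and the regularity conditions
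hold. These conditions are closed by Lemma \ref{closed}$(i)$, applied to
$\Pi^\circ\times_\Lambda\Pi^\circ$ and to $\Pi$. This proves $(i)$.

\step{2} Fix $l$ and a pencil with finite base scheme $\Delta$. Consider a
quasibundle with $\Delta_T\subset U$. Suppose we are given trivializations of $L$,
and of $P$ on the subscheme defined by the $2l$-th power of the ideal of
$\Delta$. Then $\mathcal{W}_l(qn)$ is the pullback of a \emph{fixed} bundle
$\mathcal{W}$ under $Y\setminus\Delta\to\PP^1$. Fix a surjection
$\OO(-a)^N\to\mathcal{W}^\vee$, where $a$ may be taken as large as we wish. Then
$\iota(\kappa_l)$ gives a map
$$
\kappa:\ \OO(-a)^N\to F
$$
on $U$, compatible with base change. Over a field and for $l\gg0$, it is
surjective at every $x\notin\Delta$ whose curve $C$ is not in $\Xi$.

\step{3} Let $x$ be a nonsingular geometric point over $t\in T$. For a general
pencil we have $\Delta_t\subset U$ and $x\notin\Delta$, and the member through
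$x$ is not in $\Xi_t$. In an \'etale neighbourhood of $t$ we then have the map
$\kappa$. Its $r\times r$ minors extend to sections of $\OO(ra)$ on $Y_T$. By
Step 2, applied to the fiber over $t$, one of them is nonzero at $x$ if $l\gg0$.
The corresponding $r$ sections trivialize $F$ near $x$, so $P$ extends over $x$.

Now take $U$ maximal. The nonsingular points are those lying on a curve
$C\in\Lambda_U$ with $\iota(C)\neq0$, so they form an open set. This proves
$(ii)$. The substack $Bun_n(Y)$ is defined by the open conditions that
$Z=\emptyset$ and $\iota$ is invertible.

\step{4} Fix $l$ and two pencils. Let $\V'$ classify quasibundles for which both
base schemes avoid $Z$, equipped with the trivializations of Step 2, and such that
the sum of the two maps $\kappa$ is surjective on a big open set. The morphism
$\V'\to\V_n(Y)$ is representable, smooth and of finite type.

These morphisms cover $\V_n(Y)$. Indeed, given $(P,\Xi)$, choose two pencils not
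contained in $\Xi$, such that no member of the first lying in $\Xi$ shares a
component with a member of the second lying in $\Xi$. Then take $l\gg0$.

Finally, $Pl\times_{Rat(Y)}\V'$ is a scheme of finite type by $(i)$. It carries
two maps from a sum of line bundles to $F$, one from each factor. The closed
subscheme where they agree is $\V'$. So $\V'$ is a scheme of finite type. The
diagonal of $\V_n(Y)$ is affine by $(i)$ and Lemma \ref{closed}$(ii)$, and $(iii)$
follows. $\square$

\subsection{Families over a normal base.}

\begin{lemma}\label{normal}
Let $T$ be normal and connected, and let $P$ be a rational bundle over $T$ whose
generic fiber has $c_2=n$.
\begin{enumerate}
\item[(i)] $P$ has a unique structure of a quasibundle of degree $n$. Its singular
set is the complement of the maximal domain of $P$, and each $\Xi_t$ has the form
$\sum m_x\Lambda_x$.
\item[(ii)] Suppose $T=\Spec R$, with $R$ as in Section 2.2. Then the multiplicity
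$m_x$ at the closed point depends only on the restriction of the formal family to
$D_x^\circ$.
\end{enumerate}
\end{lemma}
\pf Take $U$ maximal. It contains the generic fiber, so the complement of
$\Lambda_U$ in the normal scheme $\Lambda_T$ has codimension $\geq2$. Hence there
is an isomorphism $\iota:\lambda_P\simeq\OO(qn)\boxtimes L$ with $L$ a divisorial
sheaf on $T$. The sheaf $L$ is invertible because $\Lambda_U\to T$ is faithfully
flat. The sections $\iota(\kappa_l)$ are regular by normality, and uniqueness
follows from separatedness. Since $\iota$ is invertible on $\Lambda_U$, we get
$(i)$.

If $R=\C[[t]]$, then $j_*F$ is flat with torsion free special fiber
$\mathcal{E}\subset F_0$, and $\lambda_{j_*F}$ extends $\lambda_P$ to
$\Lambda_T$. The map $\lambda_{F_0}\to\lambda_{\mathcal{E}}$ has divisor
$\sum \mathrm{length}_x(F_0/\mathcal{E})\,\Lambda_x$. By Proposition \ref{alg},
$m_x$ is thus the colength of the image of $\Gamma_x$ in
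$H^0(D_x^\circ,F_0)$. To compare two families over a general $R$, restrict both to
an arc $\Spec\C[[t]]\to\Spec R$ whose generic point lies in the open set over
which they are defined everywhere. $\square$

\medskip
\noindent\textbf{Definition.} Take the closure of $Bun_n(Y)$ in the open substack
of $\V_n(Y)$ where $P$ is unobstructed. Let $\U_n(Y)$ be its normalization.

\medskip
This is a normal stack of dimension $d_n$, in which the smooth stack of
unobstructed bundles is open and dense. A family as in Lemma \ref{normal} with
unobstructed fibers lifts uniquely to $\U_n(Y)$.

\subsection{The local model.}

Let $\mathbb{S}=\PP^1\times\PP^1\supset\mathbb{A}^2$, with coordinates $z,w$. A
\emph{framing} is a trivialization along $\mathbb{S}\setminus\mathbb{A}^2$. Framed
$G$-bundles with $c_2=m$ form a smooth irreducible variety $B_m$ of dimension
$2\check hm$, see \cite{BFG}.

Let $\widetilde{\mathcal{A}}$ be the variety of framed torsion free sheaves of
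rank $r$ with $c_2=qm$, and $\mathcal{A}$ its affinization. The morphism
$\widetilde{\mathcal{A}}\to\mathcal{A}$ is projective, and it remembers the double
dual of a sheaf and the cycle of its singularities, see \cite{Na}. Let $f(z)$ and
$f'(w)$ be the characteristic polynomials of the two ADHM endomorphisms. Where
$f\neq0$ the universal sheaf is trivial on the lines $z=const$, so the framing
trivializes it. The same holds where $f'\neq0$. The transition matrix between the
two trivializations descends to $\mathcal{A}$, and it takes values in $G$ over
$B_m$.

Let $M_m$ be the normalization of the closure of $B_m$ in $\mathcal{A}$. This is
the normalization of the Uhlenbeck space of \cite{BFG}. The transition matrix
defines a framed rational bundle $Q$ over $M_m$. Being an irreducible cone, $M_m$
has a single point $o$ over the vertex of $\mathcal{A}$. At $o$ the bundle $Q$ is
trivial and is defined off $0\in\mathbb{A}^2$.

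Every framed rational bundle over a normal connected $T$, with generic $c_2=m$, is
a pullback of $Q$. Indeed, consider the closure in $T\times M_m$ of the graph of
the generic point. It is proper over $T$, since over a discrete valuation ring
$j_*F$ is a flat family of framed torsion free sheaves. Its fibers are finite,
since the limiting cycle is supported outside $U$. So it is the graph of a
morphism.

\subsection{Gluing.}

\begin{theorem}\label{gluing}
Let $P$ be an unobstructed bundle on $Y$, and $\xi=\sum n_ix_i$ an effective cycle
with support $Z$ such that $c_2(P)+\deg\xi=n$.
\begin{enumerate}
\item[(i)] There is exactly one point $u$ of $\U_n(Y)$ over the quasibundle
$(P,\,q\sum n_i\Lambda_{x_i})$. Every $\C$-point of $\U_n(Y)$ is of this form.
\item[(ii)] The miniversal deformation ring of $u$ is the completed local ring $S$
of $H^1(Y,\ad P)\times\prod M_{n_i}$ at the origin. On $D_{x_i}^\circ$ the
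miniversal formal family is the pullback of $Q$ from $M_{n_i}$.
\item[(iii)] The Kodaira--Spencer map from the tangent space of $\Spec S$ to
$H^1(Y\setminus Z,\ad P)$ restricts to the natural inclusion on $H^1(Y,\ad P)$.
The projection of the tangent space to $H^1(Y,\ad P)$ factors through this map.
\end{enumerate}
\end{theorem}
\pf Choose formal coordinates and a formal trivialization of $P$ at each $x_i$.
Write $H^1=H^1(Y,\ad P)$.

\step{1} Consider three deformation groupoids on Artin local rings $A$. The first,
$Def_Y$, classifies deformations of $P|_{Y\setminus Z}$. The second, $Def_{loc}$,
classifies deformations of its restriction to $\coprod D_{x_i}^\circ$. The third,
$Def_{\mathbb{S}}$, classifies one framed deformation of the trivial bundle on
$\mathbb{S}\setminus0$ for each $i$.

Since $P$ is unobstructed, $H^2(Y\setminus Z,\ad P)=0$ and the sequence
$$
0\to H^1\to H^1(Y\setminus Z,\ad P)\to
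\textstyle\bigoplus_i H^1(D_{x_i}^\circ,\ad P)\to0
$$
is exact. So the restriction $Def_Y\to Def_{loc}$ is smooth.

An object of $Def_{\mathbb{S}}(A)$ is given by unique transition functions in
$\exp(\m_A\otimes z^{-1}w^{-1}\g[z^{-1},w^{-1}])$, one for each $i$. Hence
$Def_{\mathbb{S}}\to Def_{loc}$ is bijective on tangent spaces. Moreover, if
$\widehat H^1$ is the completion of $H^1$ at zero, then
$\widehat H^1\times Def_{\mathbb{S}}$ is a smooth functor and an increasing union
of a sequence of Artin schemes.

Start with the tautological family over the first order neighbourhood of zero in
$H^1$, and lift successively along this sequence. We obtain a morphism over
$Def_{loc}$,
$$
\Phi:\ \widehat H^1\times Def_{\mathbb{S}}\to Def_Y .
$$
It is bijective on tangent spaces and its source is smooth, so $\Phi$ is smooth.

\step{2} Apply $\Phi$ to the tautological family over $S$. Near $x_i$ the result is
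isomorphic to $Q$, so it admits an algebraization by Proposition \ref{alg}. The
ring $S$ is a normal domain. By Lemma \ref{normal}$(ii)$ the multiplicity at $x_i$
is $qn_i$, and hence the generic fiber has $c_2=n$. We get a morphism
$\beta:\Spec S\to\U_n(Y)$, whose closed point lies over
$(P,\,q\sum n_i\Lambda_{x_i})$.

\step{3} Conversely, let $u$ be any $\C$-point of $\U_n(Y)$, with miniversal ring
$R$. This ring is a normal domain whose generic point maps to $Bun_n$. By Lemma
\ref{normal}, $u$ lies over some $(P,\sum m_i\Lambda_{x_i})$, and the family over
$R$ is defined along $Y\setminus\{x_i\}$.

Since $\Phi$ is smooth, the formal family over $R$ equals $\Phi(\tau,(Q_i))$ for
some $\tau\in\widehat H^1(R)$ and some framed formal families $Q_i$. By
Proposition \ref{alg} each $Q_i$ admits an algebraization, and the framing
algebraizes by Grothendieck's existence theorem. If $n_i$ denotes the generic
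$c_2$ of $Q_i$, then $m_i=qn_i$ by Lemma \ref{normal}$(ii)$. By Section 3.3, $Q_i$
is induced by a morphism $\Spec R\to M_{n_i}$, which sends the closed point to
$o$.

Together with $\tau$ these morphisms give a local morphism
$\gamma:\Spec R\to\Spec S$. By uniqueness of algebraizations and of lifts to
$\U_n(Y)$, the composition $\beta\gamma$ is the miniversal morphism. Thus $u$ is
the closed point of $\beta$, which proves $(i)$.

\step{4} By versality, $\beta$ lifts to $\Spec S\to\Spec R$. The composition
$R\to S\to R$ is an automorphism, by miniversality. So $\gamma^*:S\to R$ is
surjective. By $(i)$ we have $Aut(u)=Aut(P)$, and then \eqref{RR} gives
$$
\dim R=d_n+h^0(\ad P)=h^1(\ad P)+2\check h\textstyle\sum n_i=\dim S .
$$
As $S$ is a domain, $\gamma$ is an isomorphism. This proves $(ii)$, and $(iii)$
follows from the construction of $\Phi$. $\square$

\begin{cor}\label{points}
Let $T$ be normal and connected. Morphisms $T\to\U_n(Y)$ are equivalent to pairs
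$(P,\zeta)$, where $P$ is a rational bundle with unobstructed fibers and generic
$c_2=n-s$, and $\zeta:T\to Sym^sY$ is a morphism. The singular set is the union of
the support of $\zeta$ and the set where $P$ does not extend. In particular
$\U_n(Y)$ depends neither on $V$ nor on $\OO(1)$.
\end{cor}
\pf By Theorem \ref{gluing}$(i)$ the finite morphism $\U_n(Y)\to\V_n(Y)$ is
injective on $\C$-points, and its image consists of the unobstructed points with
$\Xi=q\sum n_i\Lambda_{x_i}$. These properties are constructible and the
characteristic is zero, so they hold over every field.

Given $(P,\zeta)$, multiply the map $\iota$ of Lemma \ref{normal} by the $q$-th
power of the equation of $\sum_{x\in\zeta}\Lambda_x$. The generic point of the
resulting quasibundle lifts uniquely to $\U_n(Y)$. By normality, so does $T$.
Conversely, given $T\to\U_n(Y)$, the cycle at the generic point is supported on
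$Z$, which is finite over $T$. So it extends to $T$, again by normality.
$\square$

\section{Hecke modifications on a blow-up.}

From now on test schemes are derived, with $\pi_0$ noetherian and each $\pi_i$
coherent. Stacks are \'etale hypersheaves of spaces, as in \cite{TV}, and all
fiber products are derived.

Let $\BB(Y)$ be the stack of pairs $(Z,P)$, where $Z\subset Y_T$ is a closed subset
finite over $T$ and $P$ is a $G$-bundle on its complement. Here $Z$ is part of the
data. The open substack $Z=\emptyset$ is the derived stack $\mathbf{Bun}(Y)$ of
$G$-bundles. Proposition \ref{quasi}$(ii)$ gives a morphism $\U_n(Y)\to\BB(Y)$,
whose image lies in the open substack where the fibers are unobstructed.

The coroot $\theta^\vee$ of the highest root defines a grading
$\g=\bigoplus_{i=-2}^2\g_i$, with $\dim\g_{\pm2}=1$ and
$\dim\g_{\pm1}=2\check h-4$. Let $Y_J$ be the blow-up of a finite set
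$J\subset Y$, with exceptional divisor $E$. We use three group schemes on $Y_J$,
all equal to $G$ off $E$:
\begin{itemize}
\item the constant group scheme $\G_0$;
\item the automorphism group scheme $\G_1$ of the $G$-bundle
$\theta^\vee(\OO(-E))$, so that $\G_1$-torsors are equivalent to $G$-bundles;
\item the closure $\G_{01}$ of the diagonal $G$ in $\G_0\times\G_1$.
\end{itemize}
They are pulled back from $\mathbb{G}_m$-equivariant flat group schemes on
$\mathbb{A}^1$, and they are smooth by Cartier's theorem. Their Lie algebras are
\begin{equation}\label{lie}
\g\otimes\OO,\qquad \bigoplus\g_i\otimes\OO(-iE),\qquad
\bigoplus\g_i\otimes\OO(-\max(i,0)E).
\end{equation}

Let $\HH_J(Y)$ be the stack of closed subsets $Z\subset(Y\setminus J)_T$, finite
over $T$, together with a $\G_{01}$-torsor on $(Y_J)_T\setminus Z$ which is trivial
on $E$ in every geometric fiber. The Lie algebra of $\G_{01}$ has nonnegative
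degrees on $E$. So this triviality is an open condition, and it implies triviality
on the formal neighbourhood of $E$.

The induced $\G_0$-torsor is the pullback of a unique bundle $P$ on
$Y_T\setminus Z$, because the derived direct image of $\OO_{Y_J}$ is $\OO_Y$. The
induced $\G_1$-torsor gives a $G$-bundle $\widetilde P$. We obtain a
correspondence
$$
\BB(Y)\xleftarrow{\ \rho_0\ }\HH_J(Y)\xrightarrow{\ \rho_1\ }\BB(Y_J).
$$
Note that $\HH_J(Y)$ is the fiber product over $\BB(Y)$ of the stacks $\HH_y(Y)$,
$y\in J$. We call a point of $\HH_J(Y)$ \emph{sufficient} if $\widetilde P$ is
unobstructed.

\begin{lemma}\label{hecke}
\begin{enumerate}
\item[(i)] The morphism $\rho_0$ is representable and smooth. Its image is the locus
$Z\cap J=\emptyset$.
\item[(ii)] The morphism $\rho_1$ is representable. Any base change of it is
\'etale locally the derived zero locus of $|J|$ functions.
\item[(iii)] We have $c_2(\widetilde P)=c_2(P)+|J|$, and $H^2(\ad\widetilde P)$ is
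a quotient of $H^2(\ad P)$.
\item[(iv)] Every geometric point $(Z,P)$ has a sufficient modification with
$|J|=h^2(\ad P)$, and $J$ can be chosen in any nonempty open subset of $Y$.
\end{enumerate}
\end{lemma}
\pf Each map $\G_{01}\to\G_i$ is a finite composition of dilatations along
subgroups over $E$, by Theorem 1.4 of \cite{WW}. Lifting a torsor to a dilatation
is the same as reducing its restriction to $E$ to the subgroup \cite{MRR}. This
remains true over derived bases, by induction on the Postnikov tower, since the
Lie algebra of the dilatation is the kernel of the surjection onto the normal
bundle of the subgroup.

So $\rho_i$ is an iterated space of sections of smooth quasi-projective bundles over
$E$. It is therefore representable, with relative tangent complex
$R\Gamma(\ad_i/\ad_{01})$, where $\ad_0,\ad_1,\ad_{01}$ are the three adjoint
bundles. By \eqref{lie},
$$
\ad_0/\ad_{01}\simeq\g_1\otimes\OO_E\,\oplus\,\g_2\otimes\OO_{2E},\qquad
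\ad_1/\ad_{01}\simeq\g_{-1}\otimes\OO_E(E)\,\oplus\,\g_{-2}\otimes\OO_{2E}(2E).
$$
For each point of $J$, the first sheaf has $(h^0,h^1)=(2\check h-1,0)$ and the
second has $(h^0,h^1)=(0,1)$. Hence $\rho_0$ is smooth. Any formal trivialization of
$P$ at $J$ defines a point of its fiber, which proves $(i)$. The morphism $\rho_1$
is unramified and quasi-smooth of virtual codimension $|J|$, which gives $(ii)$ by
Proposition 2.3.8 of \cite{KR}.

The same numbers and \eqref{RR} give the formula for $c_2$. They also give
$H^2(\ad_{01})=H^2(\ad P)$ and an exact sequence
\begin{equation}\label{long}
0\to H^1(\ad_{01})\to H^1(\ad\widetilde P)\to\C^J\to H^2(\ad P)\to
H^2(\ad\widetilde P)\to0 .
\end{equation}
This proves $(iii)$.

By \eqref{lie} and Serre duality, $H^2(\ad\widetilde P)^\vee$ is the space of
sections of $\ad P\otimes\omega_Y$ whose $\g_2$-component vanishes at each point of
$J$. Given a nonzero section, choose a general point. Since $\g$ is an irreducible
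representation, there is a trivialization at that point in which the
$\g_2$-component is nonzero. This lowers $h^2$ by one, and $(iv)$ follows by
induction. $\square$

\begin{prop}\label{key}
Over the open substack of $\HH_J(Y)$ where $P$ is unobstructed, there is an
equivalence
$$
\rho_0^*\,\U_n(Y)\simeq\rho_1^*\,\U_{n+|J|}(Y_J).
$$
Both sides are classical normal stacks in which the locus $Z=\emptyset$ is dense.
The space of such equivalences is contractible.
\end{prop}
\pf The left side has the stated properties because $\rho_0$ is smooth.

Consider a $\C$-point of the right side. By Theorem \ref{gluing} and Lemma
\ref{hecke}$(ii)$, its formal chart is the derived zero locus of $|J|$ functions on
the completion of $H^1(\ad\widetilde P)\times\prod M_{n_i}$. A tangent vector in
$H^1(\ad\widetilde P)$ is killed by their differentials exactly when it lifts to
$\HH_J(Y)$, that is, when it lies in $H^1(\ad_{01})$. By \eqref{long} this subspace
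has codimension $|J|$. So the functions can be taken as some of the coordinates on
the first factor. The zero locus is therefore classical, and is the completion of
$H^1(\ad_{01})\times\prod M_{n_i}$. It is normal. By Theorem \ref{gluing}$(ii)$
and Lemma \ref{normal}, its generic bundle has $c_2=n+|J|$, so $Z$ is generically
empty.

Each side thus carries a rational bundle on $Y$ with generic $c_2=n$, and one on
$Y_J$ with generic $c_2=n+|J|$. Both have unobstructed fibers. By Lemma
\ref{normal} each side maps uniquely to the other. These maps preserve $Z$, which
is the set where the bundles do not extend. The uniqueness shows that the maps are
mutually inverse and that the space of equivalences is a point. $\square$

\section{The derived Uhlenbeck stack.}

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective surface, $G$ a simple, simply connected
group, and $n$ an integer. There is a canonical derived Artin stack $DUhl_n(X)$,
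locally almost of finite type, with a morphism to $\BB(X)$, which has the following
properties.
\begin{enumerate}
\item[(i)] The open substack $Z=\emptyset$ is the derived stack $\mathbf{Bun}_n(X)$.
The open substack where $P$ is unobstructed is $\U_n(X)$.
\item[(ii)] For a normal connected scheme $T$, morphisms $T\to DUhl_n(X)$ are
equivalent to pairs $(P,\zeta)$, where $P$ is a rational bundle with generic
$c_2=n-s$ and $\zeta:T\to Sym^sX$ is a morphism. In particular the groupoid of
$\C$-points is $\coprod_s Bun_{n-s}\times Sym^sX$. The classical truncation has
affine diagonal.
\item[(iii)] For every point $u=(P,\sum n_ix_i)$ there is an \'etale neighbourhood
$W$ of the origin in $H^1(\ad P)\times\prod M_{n_i}$, a morphism
$ob:W\to H^2(\ad P)$ vanishing at the origin, and a smooth morphism of relative
dimension $h^0(\ad P)$
$$
W\times_{H^2(\ad P)}\{0\}\longrightarrow DUhl_n(X)
$$
which sends the origin to $u$.
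\item[(iv)] For every finite $J\subset X$ there is an equivalence
$\rho_0^*\,DUhl_n(X)\simeq\rho_1^*\,DUhl_{n+|J|}(X_J)$ over $\HH_J(X)$.
\end{enumerate}
\end{theorem}
\pf Properties $(i)$ and $(iv)$ dictate what $DUhl_n(X)$ must be over the sufficient
locus in $\HH_J(X)$. We show that these pieces descend to $\BB(X)$.

\step{1} Consider pairs $a=(I,J)$ of finite subsets $I\subset J\subset X$. They form
a poset, with an arrow $(I,J)\to(I',J')$ whenever $I\subset I'\subset J'\subset J$.
Define two open substacks:
\begin{itemize}
\item $\BB_a\subset\HH_J(X)$, where the modification at the points of $I$ is already
sufficient;
\item $\HH_a\subset\HH_{J\setminus I}(X_I)$, where the bundle on $X_I$ is
unobstructed.
\end{itemize}
Both are functors of $a$. The transition maps extend the structure group to $\G_1$
over $I'\setminus I$ (in the case of $\HH_a$), and extend it to $\G_0$ and blow down
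over $J\setminus J'$. They respect the open conditions by Lemma
\ref{hecke}$(iii)$. Extension to $\G_1$ over $I$ gives a natural transformation
$\BB_a\to\HH_a$. We claim that
\begin{equation}\label{colim}
\operatorname{colim}_a\BB_a\longrightarrow\BB(X)
\end{equation}
is an equivalence.

It suffices to check this on stalks, so fix a point of $\BB(X)$ with values in a
strictly henselian $T$. Let $\mathcal{C}$ be the $\infty$-category whose objects are
pairs $(J,\phi)$, with $\phi$ a sufficient lift of the point to $\HH_J(X)$, and whose
morphisms restrict $\phi$ to a subset of $J$. The fiber of \eqref{colim} is the
classifying space of the twisted arrow category of $\mathcal{C}$. This is equivalent
to the classifying space of $\mathcal{C}$.

The category $\mathcal{C}$ is the filtered union, over finite $\Sigma\subset X$, of
the full subcategories $\mathcal{C}_\Sigma$ where $J\subset\Sigma$. By Lemma
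\ref{hecke}$(i)$ and $(iv)$ there is an object $(J',\phi')$ with
$J'\cap\Sigma=\emptyset$. The natural transformations
$$
(J,\phi)\longleftarrow(J\sqcup J',\phi\sqcup\phi')\longrightarrow(J',\phi')
$$
show that $\mathcal{C}_\Sigma\to\mathcal{C}$ is null-homotopic. So the classifying
space is contractible, as claimed. The same proof works if we only use subsets of a
fixed nonempty open subset of $X$.

\step{2} For $a=(I,J)$ put
$$
\N_a=\U_{n+|I|}(X_I)\times_{\BB(X_I)}\HH_a .
$$
This is a classical normal stack. By Proposition \ref{key}, its space of
automorphisms over $\HH_a$ is contractible. The same proposition, applied to the
surface $X_I$ and the set $I'\setminus I$, shows that for each arrow $a\to a'$ the
pullback of $\N_{a'}$ is equivalent to $\N_a$.

So the spaces of stacks over $\HH_a$ equivalent to $\N_a$ are contractible, and they
form a diagram under pullback. The limit of this diagram is contractible. In other
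words, the $\N_a$ form a cartesian diagram over $(\HH_a)$ in an essentially unique
way.

Pull this diagram back along $\BB_a\to\HH_a$. By \eqref{colim} and descent in an
$\infty$-topos (Theorem 6.1.3.9 of \cite{HTT}), there is a unique stack $DUhl_n(X)$
over $\BB(X)$ with compatible equivalences
\begin{equation}\label{def}
DUhl_n(X)\times_{\BB(X)}\BB_a\simeq\N_a\times_{\HH_a}\BB_a .
\end{equation}
By Corollary \ref{points}, no choice enters this definition.

For $a=(I,I)$ the right side of \eqref{def} is
$\mathbf{W}_I=\rho_1^*\,\U_{n+|I|}(X_I)$. By Lemma \ref{hecke}$(ii)$ it is a derived
Artin stack, locally almost of finite type. By Lemma \ref{hecke}$(i)$ and $(iv)$ the
morphisms $\mathbf{W}_I\to DUhl_n(X)$ are representable, smooth and jointly
surjective. Hence $DUhl_n(X)$ is such a stack as well.

\step{3} Taking $I=\emptyset$ gives the second half of $(i)$. Over the locus
$Z=\emptyset$, the morphism $\U_{n+|I|}(X_I)\to\BB(X_I)$ is the open embedding of the
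unobstructed bundles with $c_2=n+|I|$, since their derived stack is smooth. With
\eqref{def} and Lemma \ref{hecke}$(iii)$ this gives the first half.

For $(iv)$, compute both sides using pairs $(I',J')$ in $X\setminus J$. Over
$\BB_{(I',J')}\times_{\BB(X)}\HH_J(X)$ each side is pulled back from a stack over
$\HH_{(I',J'\cup J)}$. Proposition \ref{key} identifies these two stacks uniquely, so
the identifications descend.

The description in $(ii)$ is local for the smooth topology on $T$. We may therefore
choose a sufficient modification, and the description follows from \eqref{def} and
Corollary \ref{points}. It does not depend on the modification, because the
equivalences of Proposition \ref{key} preserve cycles by Lemma \ref{normal}$(ii)$.

Now take two points with values in a classical scheme $T$. The isomorphisms between
their rational bundles form an affine $T$-scheme. Locally on that scheme, choose a
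common sufficient modification away from both singular sets. Since
$\U_{n+|I|}(X_I)\to Rat(X_I)$ is representable and separated, the isomorphisms of the
two points form a closed subscheme. So the diagonal is affine.

\step{4} It remains to prove $(iii)$. Choose a sufficient modification of $u$ with
$|I|=h^2(\ad P)$. Then \eqref{long} gives $\C^I\simeq H^2(\ad P)$ and
$H^1(\ad\widetilde P)=H^1(\ad_{01})$.

By Theorem \ref{gluing} and Artin approximation \cite{Ar}, there is an \'etale
neighbourhood $W'$ of the origin in $H^1(\ad\widetilde P)\times\prod M_{n_i}$ with a
smooth morphism to $\U_{n+|I|}(X_I)$ which agrees with the formal chart to first
order. By Lemma \ref{hecke}$(ii)$, after shrinking $W'$ in the \'etale topology, there
is a morphism $ob:W'\to H^2(\ad P)$ whose derived zero locus $\mathbf{Z}'$ is smooth
over $\mathbf{W}_I$. So $\mathbf{Z}'$ is smooth over $DUhl_n(X)$.

The fiber of $\mathbf{Z}'$ over $u$ is smooth over the fiber of $\rho_0$, whose
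tangent space is $H^0(\ad_0/\ad_{01})$. By Theorem \ref{gluing}$(iii)$, the tangent
space of the fiber of $\mathbf{Z}'$ therefore projects onto the image of
$H^0(\ad_0/\ad_{01})$ in $H^1(\ad_{01})$. This image is the kernel of the surjection
$H^1(\ad_{01})\to H^1(\ad P)$.

Choose linear forms on $H^1(\ad_{01})$ which restrict to a basis of the dual of this
kernel, and let $W\subset W'$ be their zero locus. Then $W$ is \'etale over
$H^1(\ad P)\times\prod M_{n_i}$. The forms have independent differentials on the fiber
over $u$. So, near the origin, the derived zero locus of $ob|_W$ is still smooth over
$DUhl_n(X)$. Comparing virtual dimensions by \eqref{RR} gives the relative dimension
$h^0(\ad P)$. $\square$

\medskip
\noindent\textbf{Example.} Let $X$ be a K3 surface and $n=1$. The stratum
$BG\times X$ of trivial bundles with one singular point has dimension $2-\dim G$.
This is larger than $d_1=2\check h-2\dim G$. Here $M_1$ is the product of
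$\mathbb{A}^2$ with the closure of the minimal nilpotent orbit, and the chart is the
derived zero locus of a map to $\g$ defined near the origin of $M_1$.

\section{The virtual structure sheaf and compactness.}

Write $Uhl_n$ for the classical truncation of $DUhl_n=DUhl_n(X)$. The structure sheaf
of each chart in Theorem \ref{main}$(iii)$ is a Koszul complex. This gives the
following.

\begin{cor}\label{virtual}
Near a point $(P,\xi)$ we have $\pi_i\OO_{DUhl_n}=0$ for $i>h^2(\ad P)$. So every
quasi-compact open substack of $Uhl_n$ has a virtual structure sheaf
$$
\OO^{vir}=\sum(-1)^i[\pi_i\OO_{DUhl_n}]
$$
in the Grothendieck group of coherent sheaves. It extends the usual virtual structure
sheaf of $Bun_n$. Every irreducible component of $Uhl_n$ has dimension at least $d_n$.
$\square$
\end{cor}

For vector bundles this agrees with what one obtains from torsion free sheaves.

\begin{prop}\label{gieseker}
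Let $G=SL_r$, and let $\mathbf{T}_n(X)$ be the derived stack of torsion free sheaves of
rank $r$ with trivialized determinant and $c_2=n$. There is a proper representable
morphism $\pi:\mathbf{T}_n(X)\to DUhl_n$ extending the identity of
$\mathbf{Bun}_n(X)$, and $R\pi_*\OO\simeq\OO$.
\end{prop}
\pf Restriction to the locally free locus defines $\mathbf{T}_n(Y)\to\BB(Y)$. Its fibers
depend only on a neighbourhood of $Z$, so
$\rho_0^*\mathbf{T}_n(Y)=\rho_1^*\mathbf{T}_{n+|J|}(Y_J)$.

Over the unobstructed locus $\mathbf{T}_n(Y)$ is smooth. Bundles are dense in it,
because the quotients of length $s$ of a bundle form a scheme of dimension
$(r+1)s<2rs$. By Lemma \ref{normal} it maps uniquely to $\U_n(Y)$. This morphism is
representable, birational and of finite type. It is proper, since over a discrete
valuation ring the unique limit is $j_*F$.

The varieties $M_m$ have symplectic resolutions \cite{Na}, and hence rational
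singularities. By Theorem \ref{gluing} the same kind of singularities occur on
$\U_n(Y)$. So $R\pi_*\OO=\OO$ in the unobstructed case. By uniqueness, the morphisms to
the stacks $\N_a$ form a cartesian diagram. They descend by \eqref{def}, and the
assertions follow by base change. $\square$

\medskip
Fix an ample class on $X$. We call $(P,\xi)$ \emph{semistable} if $P$ is slope
semistable, or equivalently if $F$ is.

\begin{theorem}\label{proper}
\begin{enumerate}
\item[(i)] The semistable points form a quasi-compact open substack
$DUhl_n^{ss}$, whose truncation has a proper good moduli space.
\item[(ii)] For every very ample curve $C\subset X$, the line bundle
$\det R\Gamma(C,F)^{-1}$, defined where $C\cap Z=\emptyset$, has a canonical extension
$L_C$ to $DUhl_n$.
\item[(iii)] Every perfect complex on $DUhl_n^{ss}$ has finite dimensional total
cohomology. In particular the $K$-theoretic Donaldson numbers
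$\chi(Uhl_n^{ss},\OO^{vir}\otimes\bigotimes L_{C_i}^{a_i})$ are defined for every $G$.
\end{enumerate}
\end{theorem}
\pf

\step{1} By the Mehta--Ramanathan theorem, a semistable $F$ has a semistable
restriction to a general curve of large degree, and this curve avoids $Z$. Hence
semistability is an open condition. By Bogomolov's inequality and boundedness of
semistable bundles (see \cite{HL} for these three results), together with Lemma
\ref{closed}$(ii)$, the semistable locus is a finite union of images of stacks of finite
type. So it is quasi-compact.

\step{2} By Theorem A of \cite{AHLH}, a stack of finite type with affine diagonal has a
separated good moduli space if it is $\Theta$-reductive and S-complete. These two
conditions mean the following. Let $R$ be a discrete valuation ring with uniformizer
$\varpi$. Let $T$ be $\Spec R[t]$ or $\Spec R[s,t]/(st-\varpi)$, with its standard
$\mathbb{G}_m$-action and closed fixed point $0$. Then every equivariant map from
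$T\setminus0$ must extend uniquely to $T$.

By Theorem \ref{main}$(ii)$ such a map is a pair $(P,\zeta)$. The morphism $\zeta$ is
invariant, so it factors through $\Spec R$ and extends.

Let $\mathcal{E}$ be the reflexive extension of $F$ to $X_T$. The two parameters of $T$
at $0$ form a regular sequence on $\mathcal{E}$, so $\mathcal{E}$ is flat along the fiber
over $0$. Restrict $\mathcal{E}$ to a $\mathbb{G}_m$-stable line through $0$ lying over
the closed point of $\Spec R$. By the Rees construction, the weight decomposition
$\mathcal{E}_0=\bigoplus\mathcal{E}^i$ is the associated graded of a filtration on a sheaf
which, away from finitely many points, is a semistable bundle of degree $0$.

We claim that every $\mathcal{E}^i$ has degree $0$. If $T=\Spec R[t]$, then
$\mathcal{E}^i$ is a flat specialization along $t=0$ of a direct summand of such a sheaf,
and the claim follows. In the other case the two lines give opposite filtrations. So both
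$\sum_{i\geq k}\deg\mathcal{E}^i$ and $\sum_{i<k}\deg\mathcal{E}^i$ are $\leq0$. Their sum
is $0$, and the claim follows again.

Consequently every subsheaf of each $\mathcal{E}^i$ has degree $\leq0$. So, away from
finitely many points, $\mathcal{E}_0$ is locally free and semistable. By flatness
$\mathcal{E}$ is locally free on a big open subset of $X_T$. The $G$-structure extends
there, because $SL(V)/G$ is affine. This gives the required extension, which is clearly
unique.

\step{3} Balaji's semistable reduction theorem (Theorem 1.1 of \cite{Bal}) states that a
semistable $G$-bundle on $X$ over $\C((t))$ extends, after a finite base change, to a
rational bundle with semistable special fiber. Since $Sym^sX$ is proper, Theorem
\ref{main}$(ii)$ shows that the good moduli space is proper. This proves $(i)$.

Direct image to a good moduli space is exact and preserves coherence \cite{Al}. With
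Corollary \ref{virtual} this proves the finiteness in $(iii)$.

\step{4} For $(ii)$, use only pairs $a=(I,J)$ with $J\cap C=\emptyset$, and take
$\Lambda=|C|$. The normal stack $\N_a$ carries a rational bundle on $X$. As in Lemma
\ref{normal}, its determinant bundle $\lambda$ extends to a line bundle on
$\Lambda\times\N_a$. Over the curves avoiding $J$, the bundle $\lambda$ is already defined
outside codimension two, so the extension is unique there. These extensions are therefore
compatible with the transition maps. Their restrictions to $\{C\}\times\N_a$ descend by
\eqref{def} to the required line bundle $L_C$. $\square$

\end{document}
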